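\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}

\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}[1]{\operatorname{la}(#1)}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\begin{document}

\title{\bf Linear arboricity of graphs of at least polylogarithmic maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
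\maketitle

\begin{abstract}
The {\em linear arboricity} $\la{G}$ of a graph $G$ is the least number of colors in an edge coloring of $G$ in which every monochromatic component is a path. The {\it Linear Arboricity Conjecture} of Akiyama, Exoo and Harary states that $\la{G}\le\ceil{(\D(G)+1)/2}$. The best published bounds for general graphs exceed this value by $O(\sqrt{\D(G)}\log^4\D(G))$ and by $O(\log n)$, where $n$ is the number of vertices.
\vskip .1in
We prove the conjecture for every $n$-vertex graph with $\D(G)\ge(\log n)^C$, where $C$ is an absolute constant. In particular, every such graph of odd maximum degree satisfies $\la{G}=\ceil{\D(G)/2}$.
\end{abstract}

\section{Introduction}

Graphs are finite and simple, and logarithms are natural. A graph is a {\em linear forest} if each of its components is a path. The least number of linear forests into which the edges of a graph $G$ can be split is its {\em linear arboricity} $\la{G}$. A linear forest has at most two edges at any vertex, so $\la{G}\ge\ceil{\D(G)/2}$, where $\D(G)$ is the maximum degree. For a regular graph with at least one edge, counting edges gives $\la{G}\ge\ceil{(\D(G)+1)/2}$. Akiyama, Exoo and Harary~\cite{AEH80,AEH81} conjectured that no graph needs more.

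\begin{conj}[LAC]
Every graph $G$ satisfies $\la{G}\le\ceil{(\D(G)+1)/2}$.
\end{conj}

The LAC is known when $\D(G)\le 6$ or $\D(G)\in\{8,10\}$~\cite{AEH80,AEH81,EP,Guldan}, for planar graphs~\cite{Wu,WuWu}, and for several models of random graphs~\cite{MR,GKO,DK}. For $k$-degenerate graphs, Chen, Hao and Yu~\cite{CHY} showed that $\la{G}=\ceil{\D(G)/2}$ once $\D(G)\ge 2k^2-k$, and Wdowinski~\cite{Wd} obtained the conjectured bound for $\D(G)\ge 4k-2$. At the dense end, Glock, K\"uhn and Osthus~\cite{GKO} settled large regular $n$-vertex graphs of degree at least $\floor{(n-1)/2}$, and Gao and Shan~\cite{GS} settled robust expanders of linear minimum degree.

For general graphs of maximum degree $\D$, Alon~\cite{Alon} proved in 1988 that $\la{G}\le\D/2+o(\D)$. The error term was lowered by Alon and Spencer~\cite{AS}, by Ferber, Fox and Jain~\cite{FFJ}, and then to $O(\sqrt\D\log^4\D)$ by Lang and Postle~\cite{LP}. In 2025, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDGHMM} proved that $\la{G}\le\D/2+O(\log n)$ for $n$-vertex graphs, which is the better bound when $\D\ge\log^2n$. We show that the error term can be removed altogether when $\D$ exceeds a fixed power of $\log n$.

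\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every graph $G$ on $n\ge3$ vertices with $\D(G)\ge(\log n)^C$ satisfies $\la{G}\le\ceil{(\D(G)+1)/2}$. In particular, $\la{G}=\ceil{\D(G)/2}$ if $\D(G)$ is odd.
\end{thm}

A few words on the proof. The decisive case is that of a regular graph of odd degree $\D$. There each vertex must be an end of exactly one path in the whole decomposition, so the paths must have average length $\D$. We remove, one after another, random systems of disjoint paths and cycles drawn from a maximum entropy distribution. Switching arguments show that their short cycles can be merged, or cut at little cost, until each remaining cycle spans a set that almost no edges leave. Such a set has noticeably more than $\D$ vertices unless it is close to a clique. This leaves just enough room to break all remaining cycles with one matching. Sets that are close to cliques need a separate parity argument.

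Several ingredients come from earlier work. Breaking the cycles of $2$-factors with a matching is due to Alon~\cite{Alon}, and forcing long cycles by cyclic labels appears in~\cite{AS}. The successive removal of random linear forests with unlikely ends is the strategy of~\cite{CDGHMM}, and our way of moving ends is a variant of the P\'osa rotations used there. Maximum entropy distributions on matchings were applied to edge coloring by Kahn~\cite{Kahn}. Linear forests are obtained from Hamilton decompositions in~\cite{GKO,GS}.

Section~\ref{presection} contains the auxiliary lemmas, and Section~\ref{proofsection} contains the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{presection}

This section fixes notation, quotes four known results, develops the properties of a random path-cycle system (Lemmas~\ref{lem:weights}--\ref{lem:typical}), and shows how to get rid of its short cycles (Lemma~\ref{lem:cycles}).

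For a vertex set $U$, a {\em boundary edge} of $U$ is an edge with exactly one end in $U$, and $\partial_G(U)$ is the number of these. The {\em codegree} of two vertices is the number of their common neighbors. In an oriented graph these notions, and the neighbors of a vertex, refer to the underlying graph.

Throughout, $n$ is large, $\La=\log n$ and $\La^C\le\D\le n$. The constant $C$ is so large that every fixed power of $\La$ that occurs is smaller than every fixed positive power of $\D$ that occurs. An event holds {\em whp} if it fails with probability $n^{-\omega(1)}$, so we may intersect polynomially many such events.

Besides the inequalities of Chernoff, Azuma and McDiarmid, we use the following standard form of the Chernoff bound. If $X_1,X_2,\ldots\in[0,c]$ are revealed one at a time and $\sum_i\EE(X_i\mid\text{past})$ is always at most $\mu$ (respectively, at least $\mu$), then whp
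\begin{equation}\label{eq:conc}
\textstyle\sum_iX_i\le2\mu+c\La^2\qquad(\text{respectively, }\sum_iX_i\ge\mu/2-c\La^2).
\end{equation}
We often make a sequence of choices, each uniform among the candidates still available, and stop if too few candidates remain. The {\em load} of an object is the sum, over the steps before stopping, of the conditional probabilities that it is selected. When loads are small, \eqref{eq:conc} shows that few members of any fixed set are selected, and hence that whp we never have to stop.

\begin{thm}[P\'osa~\cite{Posa}]\label{thm:posa}
In a graph with $N\ge3$ vertices and minimum degree at least $(N+t)/2$, every linear forest with $t$ edges lies in a Hamilton cycle.
\end{thm}

\begin{thm}[K\"uhn and Osthus~\cite{KO}]\label{thm:KO}
For large $N$, every regular graph on $N$ vertices whose degree is even and at least $0.9N$ decomposes into Hamilton cycles.
\end{thm}

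\begin{thm}[Delcourt and Postle~{\cite[Section 1.2]{DP}}]\label{thm:DP}
Let $r$ be large. Suppose that a $3$-uniform hypergraph has vertex set $A\cup B$, every edge has exactly one vertex in $A$, and any two vertices lie in at most $\log^2r$ edges. If all degrees in $A$ are at least $(1+r^{-1/60})r$ and all degrees in $B$ are at most $r$, then some matching covers $A$.
\end{thm}

\begin{thm}[Dependent random choice, see~\cite{FS}]\label{thm:drc}
Let $t,m$ be positive integers. A graph with $N$ vertices and average degree $\alpha N$ has a set of at least $\alpha^tN-N^2(m/N)^t-1$ vertices, any two of which have at least $m$ common neighbors.
\end{thm}

Let $D$ be an oriented graph on $n$ vertices. Give each vertex $v$ two {\em slots} $v^+$ and $v^-$, and regard an arc $uv$ as joining $u^+$ to $v^-$. This turns $D$ into a bipartite graph on the slots, whose matchings we call {\em systems}. In $D$, a system is a union of vertex-disjoint directed paths and cycles. Its uncovered slots are its {\em holes}.

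For the rest of this section, $\ka\ge\La^{10}$ is a fixed power of $\La$, we have $\D^{1/200}\le d\le\D$, and every slot has degree between $d-\sqrt\ka/2$ and $d$. The constant vector with entries $(1-\frac1{\ka d})/d$ lies in the interior of the matching polytope. Hence (see~\cite{RSW,Kahn}) there are weights $\lambda_e>0$ such that the random system $F$, chosen with probability proportional to $\prod_{e\in F}\lambda_e$, satisfies
\[
\PP(e\in F)=\frac1d\Bigl(1-\frac1{\ka d}\Bigr)\quad\text{for every arc }e.
\]
We call $F$ the {\em random system} of $D$. Each slot is a hole with probability between $1/(\ka d)$ and $\sqrt\ka/d$, and with probability exactly $1/(\ka d)$ if it has degree $d$.

Write $Z(H)$ for the total weight of the matchings of a weighted graph $H$. The identity of Heilmann and Lieb~\cite{HL} reads
\[
Z(H)Z(H-y-z)-Z(H-y)Z(H-z)=\sum_P(-1)^{|E(P)|-1}Z(H-V(P))^2\prod_{e\in P}\lambda_e,
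\]
where $P$ runs over the paths from $y$ to $z$. So holes on opposite sides are positively correlated. Applying the identity to induced subgraphs also shows that the probability that several slots on one side are all holes is at most the product of the individual probabilities. Consequently, among the slots on one side of a vertex set $U$, at least $t$ are holes with probability at most $(|U|\sqrt\ka/d)^t/t!$.

Let $\Omega_m$ be the set of systems in which the neighbors of each vertex have at most $m$ holes in total. The last bound gives $\PP(F\notin\Omega_\ka)\le e^{-\ka}$.

\begin{lemma}\label{lem:weights}
Every arc $e$ satisfies $d/\ka^6\le\lambda_e\le\ka^2d$.
\end{lemma}

\begin{proof}
Let $e$ join the slots $y,z$, and let $h(y,z)$ be the probability that both are holes. Then $\lambda_e=\PP(e\in F)/h(y,z)$, and the upper bound follows from $h(y,z)\ge(\ka d)^{-2}$.

Summing over the slots $z'$ adjacent to $y$ gives $\sum_{z'}h(y,z')\le\ka\cdot\sqrt\ka/d+de^{-\ka}\le2\ka^{3/2}/d$. Thus at least $d/4$ arcs $yz'$ with $z'\ne z$ have weight at least $d/\ka^2$. Given a system in $\Omega_\ka$ in which $y$ and $z$ are holes, add one of these arcs and delete the old arc at $z'$, if there is one. The weight is multiplied by at least $\ka^{-4}$, and $z$ remains a hole. The old partner of $z'$ is now a hole, so the new system arises in at most $\ka+2$ ways. Hence
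\[
\frac d{4\ka^4}\bigl(h(y,z)-e^{-\ka}\bigr)\le(\ka+2)\frac{\sqrt\ka}d,
\]
which gives the lower bound.
\end{proof}

To {\em insert} an arc into a system is to add it and delete the at most two arcs that share a slot with it. By Lemma~\ref{lem:weights}, this multiplies the weight by at least $1/(\ka^{10}d)$. If the result lies in $\Omega_{2\ka-1}$, then the result and the inserted arc leave at most $4\ka^2$ possibilities for the original system.

\begin{lemma}\label{lem:spread}
Let $A,B$ be disjoint sets of arcs with $|A|\le\sqrt\ka$, and let $\beta\ge\ka^{-100}$. Suppose that every slot covered by $A$ is adjacent to at least $\beta d$ slots not covered by $A\cup B$. Then
\[
\PP(A\cup B\subseteq F\text{ and }F\in\Omega_\ka)\le\Bigl(\frac{\ka^{21}}{\beta^2d}\Bigr)^{|A|}\PP(B\subseteq F).
\]
In particular, if $|B|\le d/4$, then the bound $(\ka^{22}/d)^{|A|}\,\PP(B\subseteq F)$ always holds.
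\end{lemma}

\begin{proof}
Let $a=|A|$. Take a system counted on the left, delete $A$, and treat the $2a$ freed slots in a fixed order. Join each to an adjacent slot $z$ and delete the old arc at $z$, if any. Here $z$ must not be covered by $A\cup B$, and must not have been chosen or freed earlier. There are at least $\beta d/2$ choices each time, and in total the weight is multiplied by at least $(\ka^2d)^{-a}\ka^{-16a}$.

The result contains $B$ and lies in $\Omega_{\ka+2a}$. It determines the slots $z$, whose old partners are now holes, so it arises in at most $(2\ka)^{2a}$ ways. The left side is therefore at most $(16\ka^{20}/(\beta^2d))^a\,\PP(B\subseteq F)$.
\end{proof}

We will often use that distinct directed paths of the same length, with a given vertex in a given position, cannot both lie in $F$. So the sum of $\PP(B\subseteq F)$ over such paths $B$ is at most $1$.

For a vertex $v$, let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be its incoming and outgoing arcs in $F$, when they exist. For arc sets $P,Q$, let $N(P,Q)$ be the number of vertices $v$ with $\mathrm{in}(v)\in P$ and $\mathrm{out}(v)\in Q$.

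\begin{lemma}\label{lem:typical}
Let $U$ be a set of at most $\ka d$ vertices and let $P,Q$ be sets of arcs. The following hold whp.
\begin{enumerate}[(a)]
\item The vertices of $U$ have at most $\ka^2$ holes, and $\sum_C|V(C)\cap U|/|C|\le\ka^{25}$, where $C$ runs over the cycles of $F$.
\item $\ka^{-14}|Q|/d-1\le|F\cap Q|\le\ka^{23}(1+|Q|/d)$.
\item Both $\sum_{v:\,\mathrm{in}(v)\in P}d^+_Q(v)$ and $\sum_{v:\,\mathrm{out}(v)\in Q}d^-_P(v)$ are at most $\ka^{14}(N(P,Q)+1)d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j=\floor{\sqrt\ka}$. The bound on holes follows from their negative correlation. Cycles longer than $d/\ka$ contribute at most $\ka^2$ to the sum in (a). Let $Y$ be the contribution of the others, and let $Y_j$ be the sum of the products of $j$ distinct terms of $Y$, taken in order. By Lemma~\ref{lem:spread}, applied to one arc of each cycle, the probability that $F\in\Omega_\ka$ and that $j$ given vertices lie on distinct cycles of given lengths at most $d/\ka$ is at most $(\ka^{22}/d)^j$. Hence $\EE(Y_j\mathbf 1_{\Omega_\ka})\le(\ka^{23}\La)^j$. Each term of $Y$ is at most $1$, so $Y_j\ge(Y-j)^j$ when $Y\ge j$. Markov's inequality gives (a). The upper bound in (b) follows in the same way, by counting $j$-tuples of arcs in $F\cap Q$.

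For (c), write $N=N(P,Q)$ and let $dX$ be the first sum. Fix an integer $0\le t\le n$ and put $T=\ka^{14}(t+1)$. For $0\le i\le\ka/4$, let $\mathcal E_i$ be the event that $F\in\Omega_{\ka+2i}$, $N\le t+2i$ and $X\ge T-2i$. Given a system in $\mathcal E_i$, insert an arc of $Q\setminus F$ whose tail $v$ has $\mathrm{in}(v)\in P$. There are at least $dT/2$ choices, and the result lies in $\mathcal E_{i+1}$. In the result, $v$ is one of the vertices counted by $N$. Therefore
\[
\PP(\mathcal E_i)\,\frac{T}{2\ka^{10}}\le4\ka^2(t+\ka)\,\PP(\mathcal E_{i+1}),
\]
so $\PP(\mathcal E_i)\le(8/\ka)\PP(\mathcal E_{i+1})$. Thus whp $\mathcal E_0$ fails for every $t$, as required. The second sum is symmetric. The same argument with $X=|Q|/d$ and $N=|F\cap Q|$ gives the lower bound in (b).
\end{proof}

Two arcs $xy$ and $x'y'$ with $x\ne x'$ and $y\ne y'$ are {\em partners} if $xy'$ and $x'y$ are also arcs of $D$.

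\begin{lemma}\label{lem:pieces}
Let $\Pi$ be a set of vertex-disjoint arcs. The arcs of $D$ can be partitioned into a set $S\supseteq\Pi$ and further sets, called {\em pieces}, with the following properties.
\begin{enumerate}[(a)]
\item If $|X|,|Y|\le\ka d$, then $S$ has at most $\ka^{-230}d^2$ arcs from $X$ to $Y$.
\item Each piece has at least $d^{1.999}$ arcs, at most $\ka d$ tails and at most $\ka d$ heads. Each slot meets at most $d^{0.001}$ pieces.
\item Any two arcs of a piece have at least $d^{1.999}$ common partners.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with all arcs in $S$, and suppose that (a) fails for $X,Y$. Then $S\setminus\Pi$ has $N$ arcs from $X$ to $Y$, where $\ka^{-231}d^2\le N\le\ka d^2$. By two applications of the Cauchy--Schwarz inequality, they contain at least $N^4/(\ka d)^4-2Nd\ge\ka^{-467}N^2$ ordered pairs of partners. Theorem~\ref{thm:drc} with $t=10^4$, applied to the partner relation, gives a set of at least $d^{1.9995}$ of these arcs satisfying (c). Repeatedly discard the arcs at any slot that has fewer than $d^{0.999}$ of them. This loses at most $2\ka d^{1.999}$ arcs. Make the rest a piece, remove it from $S$, and repeat.
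\end{proof}

\begin{lemma}\label{lem:cycles}
Suppose that every slot has degree $d-1$ or $d$, and let $\Pi$ be a set of vertex-disjoint arcs. From $F$ one can construct a random system $F'$ such that the following hold.
\begin{enumerate}[(a)]
\item A slot of degree $d$ is a hole of $F'$ with probability at most $3/(\ka d)$. A vertex meets $F\triangle F'$ with probability at most $d^{-0.6}$. An arc lies in $F\setminus F'$ with probability at most $d^{-1.1}$.
\item Whp, the neighbors of each vertex have at most $\ka^{46}$ holes in $F'$ and meet at most $\sqrt d$ arcs of $F\setminus F'$.
\item Whp, every cycle $C$ of $F'$ satisfies $|C|\le\ka d$ and $\partial_D(V(C))\le\ka^{-5}|C|d$, and has at most $\ka^{-5}|C|$ arcs in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the partition of Lemma~\ref{lem:pieces} and put $\theta=\ka^{-20}$. A {\em test set} is the neighborhood of a vertex, or the set of tails or of heads of a piece. We ignore events of probability $n^{-\omega(1)}$. So we assume that $F\in\Omega_\ka$ and that Lemma~\ref{lem:typical}(a) holds for all test sets. We also assume that $F$ has at least $d^{0.998}$ arcs in each piece, and among the common partners of any two arcs of a piece.

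\medskip
{\bf Step 1. Cutting.}
A cycle $C$ of $F$ is {\em thin} if $4\le|C|\le\ka d$ and at least $\theta|C|$ of its arcs are in $S$, or if it is a triangle contained in $S$. We delete one arc from each thin cycle, independently, so that each arc of $C$ is deleted with probability at most $4/(\theta|C|)$. We show that a given vertex $z$ meets a deleted arc with probability at most $\ka^{-5}/d$.

{\bf Case 1.} $|C|\le d/4$.

Choose an arc $uv\in S$ of $C$ uniformly. Let $h,u,v,w$ be consecutive on $C$, and delete the arc leaving $w$. If $|C|=j\ge4$, then the ends of the deleted arc are the first two vertices of the path $B$ of $C$ from $w$ to $h$. Given $B$, there are at most $\ka^{-230}d^2$ choices for $uv$. By Lemma~\ref{lem:spread}, the probability that $z$ is such an end is at most
\[
\sum_{4\le j\le d/4}\frac2{\theta j}\,\ka^{-230}d^2\Bigl(\frac{\ka^{22}}d\Bigr)^3\le\frac{\ka^{-140}}d.
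\]
The same count with $h=w=z$ bounds the probability that $z$ lies on a thin triangle.

\smallskip
For longer cycles, call $uv\in S$ {\em out-rare} if $d_S^+(u)<\ka^{-70}d$, and {\em in-rare} if $d_S^-(v)<\ka^{-70}d$.

{\bf Case 2.} $|C|>d/4$, and $C$ has at least $\theta|C|/4$ out-rare arcs or that many in-rare arcs.

By symmetry assume the former. Choose an out-rare arc of $C$ uniformly and delete the arc before it. The probability that $\mathrm{out}(z)$ is out-rare is at most $\ka^{-70}$. The probability that it is followed by an out-rare arc is at most $\ka^{-70}d^2(\ka^{22}/d)^2=\ka^{-26}$. Multiplying by $16/(\theta d)$ gives a contribution of at most $17\ka^{-6}/d$.

{\bf Case 3.} Neither of the above.

At most $2\ka^{-30}d$ vertices of $C$ have $\ka^{-200}d$ or more $S$-neighbors in $V(C)$. So at least $\theta|C|/4$ arcs $uv\in S$ of $C$ are not rare and avoid these vertices. Delete one of them uniformly.

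Fix $u$, and let $B$ be the rest of the cycle. This is a path that ends at $u$, starts at an $S$-neighbor of $u$, and contains fewer than $\ka^{-200}d$ of the $S$-neighbors of $u$. The paths of this kind in any one system are nested, so the sum of $\PP(B\subseteq F)$ over them is at most $\ka^{-200}d$. Apply Lemma~\ref{lem:spread} with $A=\{uv\}$ and $\beta=\ka^{-70}/2$. It shows that $u$ is the tail of an eligible arc with probability at most $4\ka^{161-200}$. Heads are symmetric, so this case contributes at most $\ka^{-18}/d$.

\medskip
{\bf Step 2. Merging.}
Suppose that partners $xy,x'y'$ lie in different components of a system, one of which is a cycle. Replacing them by $xy',x'y$ {\em merges} the two components, and the result is a cycle only if both were cycles. So the vertex set of any cycle $C$ obtained by merging is a union of vertex sets of cycles of $F$ that are not thin. Let $F[C]$ be the set of the $|C|$ arcs of those cycles.

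We say that $C$ {\em owns} a piece $P$ if $|(F\cap P)\setminus F[C]|\le d^{0.9}$. It is {\em unsettled} if $|C|\le\ka d$ and more than $\theta|C|$ arcs of $F[C]$ lie in pieces that it does not own. An arc of $F$ is {\em usable} unless it lies on a cycle of $F$ shorter than $d^{0.8}$.

While there is an unsettled cycle $C$, choose the following, each uniformly among the arcs that are still present:
\begin{itemize}
\item an arc $e\in F[C]$ lying in a piece $P$ that $C$ does not own;
\item a usable arc $e'\in(F\cap P)\setminus F[C]$;
\item a usable common partner $f\in F$ of $e$ and $e'$.
\end{itemize}
Merge along $e,f$ if $f\notin F[C]$, and along $f,e'$ otherwise.

Stop if a test set meets more than $d^{0.4}$ deleted arcs, or if a cycle $C_0$ of $F$ with $|C_0|\ge d^{0.8}$ has lost more than $|C_0|/\sqrt d$ arcs. Every merge deletes a usable arc, so until then each cycle $C$ has lost at most $2|C|/\sqrt d$ arcs of $F[C]$. Also, a test set meets at most $2\ka^{25}d^{0.8}$ unusable arcs. Hence there are at least $\theta|C|/2$, $d^{0.9}/2$ and $d^{0.998}/2$ candidates for $e$, $e'$ and $f$, respectively.

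For $g\in F$ let $C_g$ be its cycle in $F$, with $1/|C_g|=0$ if there is none. A merge either absorbs $C$ into a path or lengthens it by at least $d^{0.8}$. So the load of $g$ in the role of $e$ is at most $(2/\theta)(1/|C_g|+\La d^{-0.8})$. These loads sum to at most $d^{0.21}$ over the arcs meeting a test set. An arc can serve as $e'$ only if $e$ is in its piece, and as $f$ only if the tail of $e$ is adjacent to its head. Its load in these two roles is therefore at most $4d^{0.21-0.9}$. Including Step~1, the total load of $g$ is at most
\begin{equation}\label{eq:load}
\frac6{\theta|C_g|}+d^{-2/3}.
\end{equation}
By \eqref{eq:conc}, whp we never stop early. When no unsettled cycle remains, delete a uniformly random arc from each cycle longer than $\ka d$. The result is $F'$.

Merging creates no holes. So (b) and the first assertion of (a) follow from Step~1, Lemma~\ref{lem:typical}(a) and \eqref{eq:conc}. By Lemma~\ref{lem:spread}, a given arc lies on a cycle of $F$ of a given length $j\le d/4$ with probability at most $\ka^{44}/d^2$. Together with \eqref{eq:load}, this shows that it lies in $F\setminus F'$ with probability at most $2d^{-5/3}$. The rest of (a) follows.

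\medskip
{\bf Step 3. The remaining cycles.}
For each piece $P$, partition the arcs of $D$ into {\em $P$-classes}. Each piece whose tails include at least $d^{0.9}$ heads of $P$ is one class, and all other arcs form one more class. By Lemma~\ref{lem:pieces}(b) there are at most $d^{0.2}$ classes. We may assume that Lemma~\ref{lem:typical}(c) holds for every piece $P$ and every $P$-class $Q$.

Let $C$ be a cycle of $F'$. Suppose that it owns $p$ pieces, and let $E$ be their union. Then $p\le2|C|d^{-0.998}\le d^{0.003}$. At most $\theta|C|$ arcs of $F[C]$ lie in pieces that $C$ does not own, and at most $\theta|C|$ are $S$-arcs on cycles of $F$ of length at least $4$. Each triangle in $F[C]$ has an arc in a piece, so the triangles contain at most $2\theta|C|+6\ka^{25}p$ arcs of $S$. Finally, $|(F\cap E)\setminus F[C]|\le pd^{0.9}$. Hence
\begin{equation}\label{eq:own}
|F[C]\,\triangle\,(F\cap E)|\le6\theta|C|.
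\end{equation}
Since $\Pi\cap E=\emptyset$ and $C$ has at most $2|C|/\sqrt d$ arcs outside $F[C]$, the assertion about $\Pi$ follows.

Let $\overline E$ be the set of arcs outside $E$. By \eqref{eq:own}, $N(E,\overline E)\le6\theta|C|$. For an owned piece $P$, the $P$-classes that are not owned pieces cover $\overline E$. Summing over all owned $P$ and these classes $Q$ gives
\[
\sum(N(P,Q)+1)\le N(E,\overline E)+p^2d^{0.9}+pd^{0.2}\le8\theta|C|.
\]
By Lemma~\ref{lem:typical}(c), both
\[
\sum_{v:\,\mathrm{in}(v)\in E}d^+_{\overline E}(v)\quad\text{and}\quad\sum_{v:\,\mathrm{out}(v)\in\overline E}d^-_E(v)
\]
are at most $8\ka^{-6}|C|d$.

Consider an arc $xy$ with $x\in V(C)$ and $y\notin V(C)$. If $xy\in\overline E$, then the first sum counts it unless $\mathrm{in}(x)\notin E$. If $xy\in E$, then the second sum counts it unless $\mathrm{out}(y)\in E$ or $y^+$ is a hole. By \eqref{eq:own} and Lemma~\ref{lem:typical}(a), at most $6\theta|C|+p\ka^2$ vertices are exceptional in these ways. So at most $17\ka^{-6}|C|d$ arcs leave $V(C)$. The number of arcs entering $V(C)$ differs from this number by at most $|C|$, and (c) follows.
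\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{proofsection}

Given $G$, put $k=\ceil{(\D(G)+1)/2}$. Take $2k$ disjoint copies of $G$, and for each vertex $v$ place a $(2k-1-d(v))$-regular graph on its $2k$ copies. This gives a $(2k-1)$-regular graph that contains $G$ and has at most $n(n+1)$ vertices. By increasing $C$ we may also assume that $n$ is large. So Theorem~\ref{thm:main} follows from the next statement.

\begin{customthm}{\ref*{thm:main}*}
Let $n$ be large, and let $G$ be a $\D$-regular graph on $n$ vertices with $\D=2k-1\ge\La^C$. Then $E(G)$ can be partitioned into $k$ linear forests.
\end{customthm}

The proof takes up the rest of the section. Set
\[
\ga=10^{-4},\qquad\si=\La^{-1000},\qquad\xi=\si^{3/2},\qquad j=\floor{\si\D}.
\]
One of the $k$ forests, called $L$, is built gradually. It is always spanning and has no isolated vertices. The ends of its paths are called {\em free}. An edge is added to $L$ only if it joins free vertices of different paths.

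\medskip
\noindent{\bf Near-cliques.}
Call $U\subseteq V(G)$ {\em clique-like} if $\D/2\le|U|\le(1+\ga)\D$ and $\partial_G(U)\le\ga\D^2$. Every set $I$ satisfies $\partial_G(I)\ge|I|(\D-|I|)$. So two clique-like sets share at most $3\ga\D$ or at least $(1-3\ga)\D$ vertices. Fix a maximal family of clique-like sets, any two of which share at most $3\ga\D$ vertices. Replace each member $U$ by the set $K$ of vertices with at least $0.7\D$ neighbors in $U$, and note that $|K\triangle U|\le5\ga\D$. We call these sets $K$ {\em near-cliques}. They have the following properties.
\begin{itemize}
\item They are pairwise disjoint, and $(1-7\ga)\D\le|K|\le(1+6\ga)\D$.
\item A vertex of $K$ has at least $0.69\D$ neighbors in $K$, and any other vertex has at most $0.71\D$.
\item Every clique-like set differs from some near-clique in at most $13\ga\D$ vertices.
\end{itemize}
A near-clique $K$ is {\em sealed} if $\partial_G(K)<\ga\D$, {\em tight} if $\ga\D\le\partial_G(K)\le\si^3\D^2$, and {\em loose} otherwise. A tight near-clique has at least $(1-2\si^3)\D$ vertices.

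\begin{claim}\label{cl:link}
Let $K$ be a near-clique, and let $H$ be a spanning subgraph of $G[K]$ with minimum degree at least $0.6\D$. Let $F$ be a linear forest in $G$ with no edge inside $K$ and with $b\le10\ga\D$ boundary edges of $K$. Let $Z\subseteq K$ consist of isolated vertices of $F$, where $1\le|Z|\le10\ga\D$ and $|Z|\equiv b\pmod2$. Then edges of $H$ can be added to $F$ to give a linear forest with degree $1$ on $Z$ and degree $2$ on $K\setminus Z$.
\end{claim}

\begin{proof}
Follow $F$ out of $K$ along each boundary edge. If the path returns to $K$, join its two ends in $K$ by a virtual edge. If it does not, put a mark on its end in $K$. Also put a mark on each vertex of $Z$. The virtual edges form a linear forest on $K$, and the number of marks is even.

Discard the components that carry two marks. Pair up the remaining marks, of which there are at least two, by new virtual edges. The virtual edges still form a linear forest, and there are at most $10\ga\D$ of them. By Theorem~\ref{thm:posa}, edges of $H$ complete it to a Hamilton cycle on the vertices that were not discarded. Add these edges of $H$ to $F$. The degrees are as required. No cycle appears, since the virtual edges between marks do not correspond to paths of $F$.
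\end{proof}

\noindent{\bf The first $j$ forests.}
A tight near-clique may have too few vertices to supply two ends for every forest. We make room by constructing some forests that have only one end in it.

\begin{prop}\label{prop:first}
There are edge-disjoint linear forests $L,F_1,\dots,F_j$, with $L$ as above, such that the graph $G'$ of the remaining edges has maximum degree at most $2(k-1-j)$ and
\begin{enumerate}[(a)]
\item every vertex has at most $\sqrt\si\D$ neighbors in $G$ that are not free;
\item every tight near-clique has at most $2j-3\xi\D$ vertices that are not free;
\item every loose near-clique $K$ satisfies $\partial_{G'}(K)\ge0.9\si^3\D^2$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $\ka=\La^{10}$, and all estimates hold whp. At each vertex, first pair up as many edges as possible that lead to the same tight near-clique, and then pair up all but one of the other edges. Orient the resulting trails consistently. At every vertex the numbers of incoming and outgoing arcs then differ by at most one, both in total and among the edges to any tight near-clique.

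Take the random system $F_0$ with $d=k$. From each component take a maximum set of disjoint edges. This leaves out at most one vertex, which we take to be an end in a path and a uniformly random vertex in a cycle. By Lemma~\ref{lem:typical}(a), every neighborhood and every near-clique contains at most $\ka^{26}$ vertices that are left out. Join each left-out vertex to a random neighbor that was neither left out nor chosen before. The edges taken form the initial forest $L$. Loads are at most $2\ka^{26}/\D$, so every neighborhood and every near-clique has at most $\ka^{27}$ vertices that are not free.

For $i=1,\dots,j$, let $F_i$ be the random system of the arcs not in $L,F_1,\dots,F_{i-1}$, with $d=k-i+\ceil{2\La^2}$. The degree hypothesis holds because, by \eqref{eq:conc}, no slot is a hole more than $\La^2+1$ times. If $K$ is a near-clique that is not sealed, then by Lemma~\ref{lem:typical}(b) each of $F_0,\dots,F_j$ has at most $\ka^{24}\partial_G(K)/\D$ of its boundary edges. So at least $99\%$ of the boundary edges of $K$ stay outside $L,F_1,\dots,F_j$. If $K$ is tight, each $F_i$ has at most $\si^2\D/3$ of them.

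\begin{claim}\label{cl:odd}
Let $K$ be tight. Given any history for which the above bounds hold, $F_i$ has an odd number of holes in $K$ with probability at least $\ka^{-37}$.
\end{claim}

\begin{proof}
A vertex is {\em normal} if it meets at most $\D/100$ boundary edges of $K$. At most $200\si^3\D$ vertices are not normal. A slot is {\em loyal} if $F_i$ covers it by an arc that is not a boundary edge of $K$. A slot of a normal vertex is loyal with probability at least $0.97$. Put $t=\ceil{\ga\D/2}$.

If all vertices are normal, let $T$ consist of $t$ remaining boundary arcs. Inserting one of them whose two slots are loyal creates exactly one new hole in $K$.

Otherwise fix a vertex $y$ that is not normal. It has more than $\D/100$ neighbors on each side of the cut. By the choice of orientation, it still has normal in-neighbors $a_1,\dots,a_t\in K$ and $b_1,\dots,b_t\notin K$. Let $T$ consist of the arcs $a_ly$ and $b_ly$. Suppose that $a_l^+$ and $b_l^+$ are loyal and that neither arc is in $F_i$. Then inserting $a_ly$ and inserting $b_ly$ lead to numbers of holes in $K$ that differ by one. So one of the two insertions changes the parity.

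In both cases we have $t$ trials, each of which gives a parity-changing insertion with probability at least $0.9$. Let $\pi$ be the probability in the claim, and assume that $\pi<1/2$. Then with probability at least $1/4$, the system $F_i$ has an even number of holes in $K$, lies in $\Omega_\ka$, has fewer than $\ka^{24}$ arcs in $T$, and has at least $t/2$ successful trials. Counting insertions gives
\[
\frac14\cdot\frac t2\cdot\frac1{\ka^{10}d}\le4\ka^2(\ka^{24}+1)\pi,
\]
so $\pi\ge\ka^{-37}$.
\end{proof}

Immediately after sampling $F_i$, make three further sets of independent choices.
\begin{itemize}
\item From each cycle of $F_i$ delete a uniformly random edge and, with probability $1/2$, also the next edge. Now $F_i$ is a linear forest. We count an isolated vertex as two ends. Every neighborhood and every near-clique contains at most $\ka^{26}$ ends.
\item Declare each tight near-clique {\em protected} for $i$ with probability $1/2$.
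\item Call an end outside the tight near-cliques {\em shared} if it has at least $\D/\La^3$ neighbors in each of two tight near-cliques. For each shared end, fix two such near-cliques and let the end pick one by a fair coin.
\end{itemize}

Let $K$ be tight. The number of ends in $K$ has the same parity as the number of boundary edges of $K$ in $F_i$. If a fraction $\alpha$ of the edges of a cycle are boundary edges, then cutting it changes this parity with probability at most $(\alpha+2\min\{\alpha,1-\alpha\})/2\le3/4$. So all the cuts together preserve the parity with probability at least $1/4$.

Call $i$ {\em lucky} for $K$ if $K$ contains an odd number of ends after the cuts, is protected, and is picked by an even number of shared ends. Given the past, this has probability at least $\ka^{-37}/16$. By \eqref{eq:conc}, each tight near-clique has at least $4\xi\D$ lucky indices.

Next we move the ends that lie outside the tight near-cliques. An {\em option} for such an end $u$ of $F_i$ is a path $wvw'$ of $F_i$ on free vertices, such that $uv$ is an unused edge of $G$ and the following holds. If $u$ is shared, the path lies in the near-clique that $u$ picked. If $u$ is not shared, the path avoids all near-cliques protected for $i$.

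Each of these ends has at least $\D/(2\La^3)$ options. Indeed, at most $2j+2$ edges at $u$ are used. By Lemma~\ref{lem:typical}(b), at most $\ka^{52}$ neighbors $v$ of $u$ are not the middle vertex of a path of $F_i$ on three free vertices. For shared $u$ the bound follows, because $F_i$ has few boundary edges at the picked near-clique. If $u$ is not shared, omit the neighbors in the at most one tight near-clique that contains $\D/\La^3$ or more of them. At least $0.28\D$ paths remain, and each tight near-clique meets at most $2\D/\La^3$ of them. Each path avoids the protected near-cliques with probability at least $1/8$, so McDiarmid's inequality gives $\D/30$ options.

Treat all these ends in turn. For each, choose a random option that is disjoint from all paths chosen before and whose edge $uv$ is still unused. Replace $wv$ and $vw'$ by $uv$ in $F_i$. This creates no cycle. The load of a vertex is at most $3\ka^{26}\cdot4\La^3/\D$ for each $i$, and at most $\si\ka^{27}$ in total. So half of the options of each end always remain.

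Afterwards, for each vertex of a chosen path that lies outside the tight near-cliques, add to $L$ a random unused edge from it to a free vertex on no chosen path. There are always at least $\D/2$ choices. The load of a vertex is $O(\si\ka^{27})$, and the total load on a tight near-clique $K$ is at most $2\partial_G(K)/\D\le2\si^3\D$.

It remains to repair each tight near-clique $K$. Every $F_i$ now has at most $\si^2\D/2$ boundary edges of $K$, and their number is odd if $i$ is lucky. Let $h_i=1$ if this number is odd and $h_i=2$ otherwise, so that $h=\sum_ih_i\le2j-4\xi\D$. Delete all edges inside $K$ from $F_1,\dots,F_j$. Add $\ceil{(h+\si^2\D)/2}$ random edges inside $K$ to $L$, one at a time. There are at least $\D^2/4$ choices each time, so loads are at most $5\si$. Among the ends of these edges choose disjoint sets $Z_i$ of $h_i$ vertices that are isolated in $F_i$. Extend $F_1,\dots,F_j$ in turn by Claim~\ref{cl:link}, using the edges inside $K$ that are still unused.

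Now every vertex has degree $2$ in all $F_i$, except that a vertex that is not free may have degree $1$ in one of them. This gives the bound on $\D(G')$. The load estimates give (a). They also show that a tight near-clique has at most $h+2\si^2\D$ vertices that are not free, which gives (b). Finally, the modifications use only $O(\D)$ further edges meeting a loose near-clique, which gives (c).
\end{proof}

\noindent{\bf A layered reserve.}
Put $d'=k-1-j$, and orient $G'$ so that every slot has degree $d'-1$ or $d'$. This orientation is kept from now on. Let
\[
q=\floor{\D^{0.2}},\qquad d_0=\floor{\D^{0.01}},\qquad m=\ceil{\La^2},\qquad d_1=d'-md_0.
\]
Select each free vertex with probability $2m\D^{-0.05}$, and give a random one of its slots a random {\em type} in $\{1,\dots,m\}$. For each typed slot, move to $L$ a random arc at that slot whose other end is free and not selected. Typed slots now have degree $d'-1$. Whp every slot is adjacent to at least $\D^{0.95}/3$ slots of each type, and every neighborhood and near-clique has lost at most $\D^{0.96}$ free vertices. Let $W$ be the set of vertices that are not free at this moment.

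Give each vertex a random label in $\mathbb Z_q$. Assign each remaining arc along which the label increases by $1$ to at most one of $R_1,\dots,R_m$, to each with probability $q^2/d'$. Whp all codegrees in $\bigcup_iR_i$ are at most $2\La^2$. Moreover, in $R_i$ every slot has $(1\pm q^{-1/3})q$ neighbors, of which at least $q\D^{-0.05}/2$ have type $i$ and at most $5\sqrt\si q$ belong to vertices of $W$.

\begin{claim}\label{cl:T}
Each $R_i$ has a subgraph $T_i$ in which slots of type $i$ have degree $d_0-1$ or $d_0$, all other slots have degree $d_0$, and every slot has at most $11\sqrt\si d_0$ neighbors in $W$.
\end{claim}

\begin{proof}
We first find arc weights in $[0,2d_0/q]$ that meet the degree bounds. By Hoffman's circulation theorem, it suffices to meet the lower bounds on each of the two sides separately, subject to all the upper bounds. Let each slot on one side spread its lower bound evenly over its arcs. A slot on the other side then receives at most
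\[
\frac{(1+q^{-1/3})qd_0-q\D^{-0.05}/2}{(1-q^{-1/3})q}\le d_0.
\]
So the weights exist. At each slot they give total weight at most $10\sqrt\si d_0$ to the arcs whose other end is in $W$. The degree bounds, the bounds $\ceil{10\sqrt\si d_0}$ on these totals, and capacity $1$ on each arc define a network flow problem. It is feasible, so it has an integral solution.
\end{proof}

Let $G_1$ consist of the remaining arcs outside $T_1,\dots,T_m$. Each slot has degree at most $d_1$ in $G_1$. From now on
\[
\ka=\si^{-20},\qquad\rho=\si^4.
\]
Choose disjoint {\em pools} $A_1,\dots,A_{\ceil\La}$ by putting each free vertex into each pool with probability $\rho$. Let $W^*$ consist of $W$ and both ends of every path of $L$ that has an end in a pool. Whp the following hold, and we fix such an outcome.
\begin{itemize}
\item Every slot has at least $0.9\rho d_1$ neighbors in each pool in $G_1$, and at least $0.9\rho d_0$ in each pool in each $T_i$.
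\item The set $W^*\setminus W$ has at most $\si^3\D$ vertices in each neighborhood of $G$ and in each near-clique, and at most $\si^3d_0$ in each neighborhood of each $T_i$.
\end{itemize}
Let $\Pi$ be the set of remaining arcs that join the two ends of a path of $L$. An edge is {\em good} if it is not in $\Pi$ and has no end in $W^*$.

\medskip
\noindent{\bf The main process.}
We maintain an oriented graph $D$ and an integer $d$ such that all slots have degree at most $d$ in $D$. A {\em step} removes a system from $D$, which becomes a new color class, moves a few arcs inside the pools to $L$, and lowers $d$ by one. In phase $0$ we start with $D=G_1$ and $d=d_1$, and continue until $d=d_0$. In phase $i$, for $1\le i\le m$, we add $T_i$ to $D$, set $d=2d_0$, and again continue until $d=d_0$.

Each color class, $L$ included, has at most two edges at a vertex, and each unused $T_i$ has at most $2d_0$. So every vertex has degree at least $2d-1$ in $D$, and every slot has degree $d-1$ or $d$. We abort the process if some slot has fewer than $\rho d/4$ neighbors in some pool, or if an event that holds whp fails.

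At the start of a step, let $X_0^i$ be the set of vertices of $A_i$ that are not free. Obtain $X^i_{t+1}$ from $X^i_t$ by adding all vertices with at least $\rho d/10$ neighbors in $X^i_t$. Then
\begin{equation}\label{eq:X3}
|X_3^i|\le(21/\rho)^3|X_0^i|.
\end{equation}
The {\em level} of a vertex $u$ is the least $i$ with $u\notin X_3^i$, or $\ceil\La+1$ if there is none.

Take the systems $F$ and $F'$ of Lemma~\ref{lem:cycles}. A hole of $F'$ at a slot of degree $d$ is {\em urgent}. We abort if an urgent hole has level $\ceil\La+1$.

Consider an urgent hole $u^+$ of level $i$; holes $u^-$ are symmetric. At least $\rho d/10$ out-neighbors $v$ of $u$ lie in $A_i\setminus X_2^i$. Each of them has at least $\rho d/10$ in-neighbors and as many out-neighbors in $A_i\setminus X_1^i$. By Lemma~\ref{lem:typical}(b),(c) and Lemma~\ref{lem:cycles}(b), whp $F'$ contains at least $d^{0.99}$ directed paths $wvw'$ with such a middle vertex $v$ and with $w,w'\in A_i\setminus X_1^i$. Every slot of $w,v,w'$ has at least $\rho d/10$ free neighbors in $A_i$.

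We repair the urgent holes in turn. For $u^+$, choose at random one of these paths whose vertices are still free, and replace $wv$ and $vw'$ by $uv$. This creates no cycle, and the new holes are $w^+$, $v^+$ and $w'^-$. At each of the three, move to $L$ a random arc of $D$ whose other end is a free vertex of $A_i\setminus\{w,v,w'\}$.

By Lemma~\ref{lem:cycles}(b), the load of a vertex as a member of a chosen path is at most $6\ka^{46}d^{-0.99}$. Its total load is therefore at most $d^{-0.9}$, and whp half of the candidates always remain. The repaired system is the new color class. Every slot of degree $d$ has lost an arc, so the step is complete.

\begin{claim}\label{cl:process}
With probability $1-o(1)$ the process is not aborted, and the following hold.
\begin{enumerate}[(a)]
\item Suppose that a phase starts with $d=d^*$. Let $Y$ count the out-neighbors, the in-neighbors or all neighbors in $D$ of a vertex within a pool, within $W^*$, or outside a near-clique. Then $Y$ stays within $d^{0.6}$ of $d/d^*$ times its initial value. Every codegree stays within $d^{0.6}$ of $(d/d^*)^2$ times its initial value.
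\item At the end, $D\subseteq T_1\cup\dots\cup T_m$.
\end{enumerate}
\end{claim}

\begin{proof}
A step removes at most three arcs at a vertex. Except with probability $2d^{-0.6}$, these are exactly its arcs in $F$. So the expected change of $Y$ is $-Y/d+O(d^{-0.6})$. Two given arcs both lie in $F$ with probability $O(\ka^{44}/d^2)$, so the expected change of a codegree $Y'$ is $-2Y'/d+O(d^{-0.6})$. Thus $Y/d$ has increments $O(d^{-1})$ and drift $O(d^{-1.6})$, while $Y'/(d(d-1))$ has increments $O(d^{-2})$ and drift $O(d^{-2.6})$. By Azuma's inequality, (a) holds whp up to the time of any abortion. In particular, every slot keeps at least $\rho d/4$ neighbors in every pool.

Let $N_i$ be the total number of urgent holes of level at least $i$ met in the process. At all times $|X_0^i|\le6N_i$. A hole of level above $i$ lies in $X_3^i$, and this set is determined before $F$ is sampled. The sum of $1/d$ over all steps is at most $2\La^2$. So Lemma~\ref{lem:cycles}(a) and \eqref{eq:X3} give
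\[
\EE N_{i+1}\le\frac{12\La^2}{\ka}\Bigl(\frac{21}\rho\Bigr)^3\cdot6\,\EE N_i\le\frac{\EE N_i}{100}.
\]
Since $N_1\le n^2$, an urgent hole of level $\ceil\La+1$ occurs with probability $o(1)$.

By Lemma~\ref{lem:cycles}(a) and the load bound, each step removes a given arc of $D$ with probability at least $1/(2d)$. An arc of $G_1$ therefore survives phases $1,\dots,m$ with probability at most $e^{-m/4}$, which gives (b).
\end{proof}

Fix such an outcome. In the final graph $D$, the arcs from label $a$ to label $a+1$ form a bipartite graph of maximum degree at most $d_0$. Color it properly with $d_0$ new colors by K\"onig's theorem, and permute these colors at random, independently for each $a\in\mathbb Z_q$. This gives $d_0$ more systems, all of whose cycles have length at least $q$.

Follow one of these colors for $q-1$ steps from a given vertex. Each step uses a new permutation, so it enters $W^*$ or uses an arc of $\Pi$ with conditional probability at most $12m\sqrt\si+1/d_0<1/100$. By \eqref{eq:conc} we may assume that every cycle in these $d_0$ colors has at least $q/2$ good edges.

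We have now partitioned $E(G)$ into $L$ and $j+d_1+md_0=k-1$ color classes of maximum degree at most $2$. The paths of $L$ with ends outside $W^*$ have not changed since the pools were chosen.

\medskip
\noindent{\bf Breaking the cycles.}
Let $\mathcal C$ be the set of monochromatic cycles that have no edge inside a sealed near-clique.

\begin{claim}\label{cl:frac}
Each $C\in\mathcal C$ has a probability distribution $p_C$ on its good edges such that all values are at most $2/q$, and $\sum_{C}\sum_{e\ni v}p_C(e)\le1-\xi/2$ for every vertex $v$.
\end{claim}

\begin{proof}
For the cycles in the last $d_0$ colors, take the uniform distribution on the good edges. They contribute at most $4d_0/q$ at each vertex.

Any other $C\in\mathcal C$ arose in a step of the main process. Let $D$ and $d$ refer to that step, so that $C$ satisfies Lemma~\ref{lem:cycles}(c). In a graph with degrees at most $2d$ and codegrees at most $c$, counting walks of length two shows that the average degree $\bar d$ inside a set $U$ satisfies
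\begin{equation}\label{eq:codeg}
\bar d^{\,2}\le c|U|+2d.
\end{equation}
After phase $0$, the graph $D$ is a union of two graphs with codegrees at most $2d_0^{0.6}$. By \eqref{eq:codeg}, sets of at most $\ka d$ vertices then span average degree $o(d)$. So $C$ arose in phase $0$, where we may take $c=2d^2/d_1+d^{0.6}$. For nonempty $U$ with $|U|\le\ka d$, \eqref{eq:codeg} now gives
\begin{equation}\label{eq:size}
\partial_D(U)\le\beta|U|d\quad\Longrightarrow\quad|U|\ge(1-\beta-\ka^{-5})\,2d_1.
\end{equation}
In particular $|C|\ge(1-o(1))\D$ and $d\ge d_1/\ka$. By Claim~\ref{cl:process}(a), every vertex has at most $7\sqrt\si d$ neighbors in $W^*$. Almost all edges at $V(C)$ stay inside it, so only $o(|C|)$ vertices of $C$ lie in $W^*$. Hence all but $o(|C|)$ edges of $C$ are good.

Two vertices of a near-clique have codegree at least $0.3\D$ in $G_1$, and so at least $d^2/\D$ in $D$. At most $4d\,\partial_D(V(C))\le4\ka^{-4}d^3$ paths of length two join $V(C)$ to its complement. Therefore
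\[
\sum_K|K\cap V(C)|\,|K\setminus V(C)|\le2\ka^{-4}\D^2,
\]
where $K$ runs over the near-cliques. Since $C\in\mathcal C$, it has fewer than $\ga\D$ vertices in any sealed near-clique. So one of the following cases applies.

{\bf Case 1.} $C$ has at most $\ka^{-3}\D$ vertices in sealed and tight near-cliques.

Let $p_C$ be uniform on the good edges of $C$ that avoid the tight near-cliques. Its values are at most $(1+o(1))/|C|$.

We show that $|C|>(1+\ga)\D$ if $C$ arose in the first $\ga k/5$ steps. At that time $D$ contains all but at most $\ga\D/4$ of the edges of $G$ at each vertex. If $|C|\le(1+\ga)\D$, then $V(C)$ is clique-like. So it differs in at most $13\ga\D$ vertices from a near-clique $K$, which must be loose. Each vertex of $K\triangle V(C)$ meets at least $\D/5$ boundary edges of $V(C)$ in $D$. Hence $|K\triangle V(C)|\le10\ka^{-4}\D$ and $\partial_D(K)\le11\ka^{-4}\D^2$. But Proposition~\ref{prop:first}(c) and Claim~\ref{cl:process}(a) give $\partial_D(K)\ge\si^3\D^2/2$, a contradiction.

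{\bf Case 2.} Some tight $K$ has $|K\setminus V(C)|\le\ka^{-3}\D$ and $|V(C)\setminus K|>\si^2\D$.

By Claim~\ref{cl:process}(a), $\partial_D(K)\le3\si^3\D d$. So \eqref{eq:size} applies to $V(C)\setminus K$ with $\beta=4\si$, and $|C|\ge1.8\D$. Let $p_C$ be uniform on the good edges of $C$. Its values are at most $1/(1.7\D)$.

{\bf Case 3.} Some tight $K$ has $|K\setminus V(C)|\le\ka^{-3}\D$ and $|V(C)\setminus K|\le\si^2\D$.

Put $s=|K\cap W|$ and $\tau=|K|-s-2d_1$. Since $2d_1\le\D-2j$, Proposition~\ref{prop:first}(b) gives $s\le2\si\D$ and $\tau\ge2\xi\D$. For $v\in K\setminus W$, let $r(v)$ be the number of vertices of $K\cap W$ that are not adjacent to $v$ in $G_1$, and let $\omega(v)=1-r(v)/d_1$. Every vertex has degree at least $2d_1-1$ in $G_1$, so
\[
\sum_vr(v)\le s(\tau+s+1)+\si^3\D^2.
\]
Give each good edge $ab$ of $C$ inside $K$ the weight $\omega(a)\omega(b)$. There are at least $|K|-2s-O(\si^2\D)$ such edges. Their total weight is thus at least
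\[
|K|-2s-O(\si^2\D)-\frac2{d_1}\sum_vr(v)\ \ge\ 2d_1-s+(1-9\si)\tau-O(\si^2\D)\ \ge\ M,
\]
where $M=2d_1-s+\xi\D\le\D$. Let $p_C$ be proportional to these weights.

\smallskip
We now add up the contributions of phase $0$ at a vertex $v\notin W$. If $v$ is in no tight near-clique, then only Cases 1 and 2 contribute. Each color gives at most $(2+o(1))/\D$, and the first $\ga k/5$ colors give at most $(2+o(1))/((1+\ga)\D)$ each. The total is at most $1-\ga^2/10$.

If $v$ is in a tight near-clique $K$, then only Cases 2 and 3 contribute. Define $s,r,\omega,M$ for $K$ as in Case 3. Each edge of $G_1$ at $v$ receives at most $\omega(v)/M$, and the $s-r(v)$ edges to $K\cap W$ receive nothing. The total is at most
\[
\frac{\omega(v)(2d_1-s+r(v))}M\le\frac{2d_1-s}M\le1-\xi.
\]
Since $4d_0/q\le\xi/2$, the claim follows.
\end{proof}

Let $g=\ceil{100/\xi}$. Give each path of $L$ a random direction and a random rank in $\{1,\dots,g\}$. A good edge joins ends of two different paths of $L$. Call it {\em forward} if it joins the last vertex of a path of some rank $a$ to the first vertex of a path of rank $a+1$. This has probability $(g-1)/(2g^2)$, and probability at most $1/(2g)$ given the choices for one of the two paths.

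Keep each forward edge $e$ of each $C\in\mathcal C$ independently with probability $2g\D^{0.1}p_C(e)$. The choices for one path affect at most four edges of a cycle, and at most two edges at a vertex off that path. So by Claim~\ref{cl:frac} and the inequalities of McDiarmid and Chernoff, whp every $C\in\mathcal C$ keeps at least $(1-3/g)\D^{0.1}$ edges, and every vertex meets at most $(1-\xi/3)\D^{0.1}$ kept edges.

Form the hypergraph with an edge $\{C,a,b\}$ for each kept edge $ab$ of $C$. Any two of its vertices lie in at most two edges. By Theorem~\ref{thm:DP}, there is a matching of $G$ that consists of one forward edge from each $C\in\mathcal C$. Move its edges to $L$. Ranks increase along forward edges, so $L$ is still a linear forest.

\medskip
\noindent{\bf Sealed near-cliques.}
Uncolor all edges inside sealed near-cliques. All $k$ classes, $L$ included, are now linear forests. We recolor the sealed near-cliques one at a time.

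Let $K$ be sealed. Some vertex of $K$ meets no boundary edge, so $|K|\ge2k$. Let $p<\ga\D$ be the number of classes that contain a boundary edge of $K$. Extend these classes by Claim~\ref{cl:link}, using disjoint sets $Z$ of one or two vertices that meet no boundary edge. Their total size $h$ satisfies $h\le2p$ and $h\equiv\partial_G(K)\equiv|K|\pmod2$.

Put $k'=k-p-1$. The number $|K|-h-2k'$ is even and lies between $2$ and $10\ga\D$. Extend one more class by Claim~\ref{cl:link}, with a set $Z$ of this size that is disjoint from the earlier ones.

In the graph of uncolored edges inside $K$, exactly $2k'$ vertices now have degree $2k'-1$, and all others have degree $2k'$. Join a new vertex to the former. The resulting graph is $2k'$-regular, so it decomposes into $k'$ Hamilton cycles by Theorem~\ref{thm:KO}. Deleting the new vertex leaves $k'$ paths. Give these to the remaining $k'$ classes, none of which has an edge meeting $K$.

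After all sealed near-cliques have been treated, $E(G)$ is partitioned into $k$ linear forests. \qed

\section{Remark}

Theorem~\ref{thm:main} does not settle the LAC in full, since it says nothing when $\D(G)<(\log n)^C$. The constant $C$ given by the proof is very large, and we have not tried to reduce it.

The number of vertices enters in two ways. First, we take union bounds over the whole graph for quantities that accumulate over many colors. Second, we use $\log n$ pools to keep repaired ends from piling up in one place. It is natural to try the Lov\'asz Local Lemma instead. The obstacle is that the weights $\lambda_e$ are determined globally, so a local change in one color can alter the distribution of every later color far away. A version of Lemma~\ref{lem:cycles} with only local dependence would be a natural first step towards a threshold on $\D(G)$ that does not depend on $n$.

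\end{document}
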